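\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{rmk}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\V}{\mathcal V}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cX}{\mathcal X}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\bn}{\mathbf n}
\newcommand{\bX}{\mathbf X}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\cof}{cof}

\begin{document}

\title[Inviscid bubble clusters]{Local existence and uniqueness for 3-D inviscid bubble clusters with triple lines and quadruple points}
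\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider finitely many ideal fluids in irrotational motion, separated by interfaces with surface tension which meet along triple lines and at quadruple points according to Young's law. We prove that every compatible initial datum generates a solution which is smooth in time and unique in a fixed parametrization, and that the compatible data are dense. The densities, the angles and the size of the data are not restricted, and there is neither viscosity nor friction at the junctions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{General setting}

This paper solves the initial value problem for a cluster of inviscid bubbles or drops. Let $m+1$ incompressible fluids fill disjoint connected open sets $\Omega_0(t),\dots,\Omega_m(t)$ of $\R^3$, of which only $\Omega_0(t)$ is unbounded. Their densities are $\rho_0\ge0$ and $\rho_1,\dots,\rho_m>0$. The interface $\Gamma_{ij}(t)$ between two cells has surface tension $\sigma_{ij}=\sigma_{ji}>0$, unit normal $\bn_{ij}$ pointing into $\Omega_j(t)$, mean curvature $H_{ij}=\dv\bn_{ij}$ and normal velocity $V_{ij}$. Three interfaces may meet along a triple line $\Gamma_{ijk}(t)$, and six at a quadruple point. For potential flows with $\na\phi_i\in L^2$, the Euler equations reduce to
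\begin{equation}\label{euler}
\left\{\begin{array}{ll}
\Delta\phi_i=0&\text{in }\Omega_i(t),\\[2pt]
\bn_{ij}\cdot\na\phi_i=\bn_{ij}\cdot\na\phi_j=V_{ij}&\text{on }\Gamma_{ij}(t),\\[2pt]
\big[\rho(\p_t\phi+\frac12|\na\phi|^2)\big]_{ij}+\sigma_{ij}H_{ij}=[c(t)]_{ij}&\text{on }\Gamma_{ij}(t),\\[2pt]
\sigma_{ij}\bn_{ij}+\sigma_{jk}\bn_{jk}+\sigma_{ki}\bn_{ki}=0&\text{on }\Gamma_{ijk}(t).
\end{array}\right.
\end{equation}
Here $[\theta]_{ij}=\theta_i-\theta_j$, and the $c_i(t)$ are Bernoulli constants. If $\rho_0=0$ the exterior is a vacuum and $\phi_0$ is discarded. The last equation is Young's law. For equal tensions it yields Plateau's laws \cite{Ta}, and \eqref{euler} with equal densities is the vortex sheet model of soap bubble clusters simulated in \cite{DBWG}.

For a smooth interface without junctions the local theory is well established. We refer to Beyer and G\"unther \cite{BG} for a single drop, to Ambrose \cite{Am} and Ambrose and Masmoudi \cite{AM} for irrotational vortex sheets, to Cheng, Coutand and Shkoller \cite{CCS} and Shatah and Zeng \cite{SZ} for flows with vorticity, and to Lannes \cite{La} for a stability criterion.

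The closest results with corners concern one fluid meeting a wall. De Poyferr\'e \cite{dP} proved a priori estimates for small contact angles without surface tension. With surface tension, Ming and Wang proved 2-D well-posedness, first for small angles \cite{MW1} and then for acute angles \cite{MW2}; see Huang, Li and Wang \cite{HLW} for a compressible fluid. In \cite{MW1,MW2} the contact points obey a friction law, which dissipates energy, and the restriction on the angle keeps the velocity Lipschitz.

For clusters of surfaces, short time existence is known for parabolic flows with triple lines and no quadruple points: see Depner, Garcke and Kohsaka \cite{DGK} and Schulze and White \cite{SW} for mean curvature flow, and Garcke and G\"o\ss wein \cite{GG} for surface diffusion.

We know of no existence result for \eqref{euler} in the presence of a triple line. The system is conservative. Moreover, one of the three angles at a triple line is at least $2\pi/3$, so a Lipschitz velocity cannot be expected.

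\subsection{Reformulated system and main results}

We describe the moving cluster as the image of a fixed smooth one.

\begin{defi}
A reference cluster is given by smooth functions $\vartheta_0,\dots,\vartheta_m$ on $\R^3$ with two properties. The cells $\Omega_i=\{\vartheta_i>\vartheta_j\ \forall j\ne i\}$ are nonempty and connected, and are bounded for $i\ge1$. At every point, if $I$ is the set of indices at which $\vartheta$ is maximal and $i\in I$, the differentials $d(\vartheta_j-\vartheta_i)$, $j\in I\setminus\{i\}$, are independent.

The faces $\Gamma_{ij}$, the edges $\Gamma_{ijk}$ and the vertices are the sets where two, three and four given functions are maximal. We write $\Gamma=\bigcup\Gamma_{ij}$, and on $\Gamma_{ij}$ we set $n_{ij}=\na(\vartheta_j-\vartheta_i)$ and $d\mu=dS/|n_{ij}|$.
\end{defi}

Norms on $\Gamma$ are taken face by face. Fix a ball $B_0$ containing $\Gamma$ in its interior, and exponents
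\[
2<p<3,\qquad 3<p_1<\frac{3p}2,\qquad s=\frac{2p}{p-2}.
\]

\begin{defi}
The space $\cX$ consists of the vector fields in $W^{2,p_1}(\R^3)$ supported in $\overline{B_0}$ whose restrictions to the faces belong to $W^{2,p}$. We put
\[
\V^\sharp=\{v_{ij}=-v_{ji}\in H^1(\Gamma_{ij}):\ v_{ij}+v_{jk}+v_{ki}=0\text{ on }\Gamma_{ijk}\},\qquad Y^\sharp=\V^\sharp\cap W^{2,p}.
\]
The subspaces $\V$ and $Y$ are defined by $\sum_j\int_{\Gamma_{ij}}v_{ij}\,d\mu=0$ for $1\le i\le m$.
\end{defi}

Let $X_0\in\mathrm{id}+\cX$ be a $C^1$ diffeomorphism such that $X_0(\Gamma)$ satisfies Young's law. In Section 2 we construct a small ball $U\subset Y$ centered at $0$ and an analytic map $\bX:U\to\mathrm{id}+\cX$ with $\bX(0)=X_0$. It preserves the volumes of the cells, and it replaces the representation of a surface as a graph. For the clusters $\bX(q(t))(\Gamma)$, the first two lines of \eqref{euler} determine $\phi$. The last two become
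\begin{equation}\label{abs}
P(q,\p_tq,\p_t^2q)+\cK(q)=0,
\end{equation}
where $P$ is the Bernoulli term and $\cK$ consists of the curvature and the defect in Young's law; see Sections 3 and 4. The left side is analytic on $U\times Y\times Y$, and it is affine and injective in $\p_t^2q$.

\begin{defi}
A pair $(q_0^0,q_1^0)\in U\times Y$ is compatible if there are $q^0_2,q^0_3,\ldots\in Y$ such that the formal series $\sum q_j^0t^j/j!$ solves \eqref{abs} to all orders at $t=0$.
\end{defi}

The $q_j^0$ are then unique. Compatibility is clearly necessary for the existence of a solution which is smooth in time. Our first result says that it is sufficient.

\begin{thm}\label{T1}
There is $p_*\in(2,3]$, depending only on the surface tensions, such that the following holds for $2<p<p_*$ and every $X_0$ as above. For every compatible pair $(q_0^0,q_1^0)$ with $q_0^0\in\frac12U$, there is $t_*>0$ such that \eqref{abs} has a unique solution
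\[
q\in C^\infty([0,t_*];U),\qquad (q,\p_tq)|_{t=0}=(q^0_0,q_1^0).
\]
The velocities, pulled back to the reference cells, are smooth in time with values in $W^{1,p}\cap L^s$ on bounded sets. The time $t_*$ is bounded below in terms of $\|q_j^0\|_Y$, $j\le8$. If each $q_j^0$ converges in $Y$ along a sequence of such data, the solutions converge in $C^\infty([0,t_*];Y)$ for a common $t_*$.
\end{thm}

The compatibility conditions are nonlinear and nonlocal. The second result shows that they can be met near any initial state.

\begin{thm}\label{T2}
Let $2<p<p_*$. Let $q_0\in\frac12U$ be such that $\bX(q_0)(\Gamma)$ satisfies Young's law, for instance $q_0=0$, and let $q_1\in\V$. Then $(q_0,q_1)$ is a limit in $Y\times\V$ of compatible pairs.
\end{thm}

\begin{rmk}
By Lemma \ref{chart}, $q_1\in\V$ can represent any $H^1$ normal velocity which preserves the volumes and keeps the three faces together along each edge. The cluster $X_0(\Gamma)$ need not be close to an equilibrium. The theorems cover soap bubble clusters with tetrahedral points, as well as compound drops in vacuum.
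\end{rmk}

\begin{rmk}
Uniqueness is proved in the parametrization $\bX$; we do not compare solutions given in unrelated parametrizations. We also do not claim that $t_*$ stays bounded below along the sequence in Theorem \ref{T2}.
\end{rmk}

\subsection{Scheme of the proof, organization of the paper and notations}

A high order energy has to be built from a derivative which commutes, up to lower order terms, with both the Dirichlet--Neumann operator and the surface tension operator. On a smooth surface, powers of the latter serve this purpose \cite{MZZ}. Here we use $\p_t$, as in \cite{RT,La,MW2}, and recover spatial regularity from the equation, as in \cite{DH}.

Two further points are specific to junctions. First, a moving junction forces the parametrization to have a tangential velocity, which the kinetic energy does not control. We measure displacements by their flux, for which the junction constraint does not depend on time. The tangential terms then preserve $\V$ and can be absorbed in the multiplier. Second, the balance of torques imposes three relations at each quadruple point, which changes the index of the surface tension operator.

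Section 2 constructs $\bX$. Section 3 treats the surface tension operator, and Section 4 the inertial force and the linearized system. Section 5 proves uniform estimates for a regularized system, from which Theorem \ref{T1} is deduced in Section 6. The appendix proves Theorem \ref{T2}.

We write $\la f,v\ra=\sum_{i<j}\int_{\Gamma_{ij}}f_{ij}v_{ij}\,d\mu$, and $L^p_\bullet$ for $L^p(\Gamma)$ modulo jumps $[c]$ of constants. A dot or a subscript $t$ denotes $\p_t$. An integer subscript on a time dependent quantity such as $q$, $T$, $P$, $\cK$ or $\kappa$ denotes a time derivative, so that $q_j=\p_t^jq$. A prime denotes the derivative in $q$.

All maps of $q$ will be real analytic. We shrink $U$ finitely many times, so that they are bounded on $U$ together with each of their derivatives. If the derivative of a map is analytic with values in operators defined on $\V$, then by symmetry any one argument of a higher derivative may be taken in $\V$ and the others in $Y$. We often use Ehrling's lemma: for a compact embedding $A_1\subset A_2$ and a continuous injection $A_2\subset A_3$, one has $\|\cdot\|_{A_2}\le\eta\|\cdot\|_{A_1}+C_\eta\|\cdot\|_{A_3}$ for all $\eta>0$.

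\section{Preliminaries}

We first lift a normal displacement to a vector field. The same operator has to act on $Y^\sharp$ and on $\V^\sharp$, although elements of $\V^\sharp$ have no values at the vertices.

\begin{lem}\label{lift}
There is a linear map $E_*$ from functions on $\Gamma$ to vector fields supported in $B_0$, such that $n_{ij}\cdot E_*v=v_{ij}$ on $\Gamma_{ij}$ for $v\in\V^\sharp$, and
\begin{itemize}
\item[(i)] $E_*:Y^\sharp\to\cX$ is bounded, and $E_*:\V^\sharp\to W^{1,r}(\R^3)$ is compact for $2\le r<3$;
\item[(ii)] $v\mapsto E_*v|_\Gamma$ is bounded on $L^r(\Gamma)$ for $1\le r\le\infty$, and from $\V^\sharp$ to $H^1(\Gamma)$, with equal traces from the three faces at each edge.
\end{itemize}
Moreover $Y$ is dense in $\V$.
\end{lem}

\begin{proof}
By a partition of unity we may work near a vertex, with phases $1,2,3,4$; neighborhoods of other points are pieces of the same model. In the coordinates $\vartheta_j-\vartheta_1$, the set $\Gamma$ is a cone made of six plane sectors. It suffices to find functions $f_1=0,f_2,f_3,f_4$ with $f_j-f_i=v_{ij}$ on $\Gamma_{ij}$, and to cut off the vector field with components $f_2,f_3,f_4$.

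Let $i<j$, let $k,l$ be the other indices, and put $y=(\vartheta_j-\vartheta_k,\vartheta_j-\vartheta_l,\vartheta_j-\vartheta_i)$. Then $\Gamma_{ij}=\{y_3=0,\ y_1,y_2\ge0\}$, $\Gamma_{jk}\subset\{y_1=0\}$ and $\Gamma_{jl}\subset\{y_2=0\}$. For $u$ on $\R^2$ set
\[
\mathcal Ru(y)=\int u\big((y_1,y_2)+y_3a\big)\chi(a)\,da .
\]
Here $\chi\in C_c^\infty(\R^2)$ has integral one and is even in each variable. Its support is chosen so that $(-a,1)$ is transversal to the six planes, which excludes only finitely many lines.

We have $\mathcal Ru=u$ on $y_3=0$. If $u$ is odd in $y_1$, then $\mathcal Ru=0$ on $y_1=0$, and likewise for $y_2$. On each of the six planes, $\mathcal Ru$ is an average of linear changes of variables in $u$, so all Sobolev norms are controlled. By Young's inequality,
\[
\|\mathcal Ru(\cdot,y_3)\|_{L^r}\le C|y_3|^{2/r-2/r_0}\|u\|_{L^{r_0}},\qquad r\ge r_0 .
\]
Since $\mathcal R$ is smoothing away from $y_3=0$, it is locally compact from $L^{r_0}(\R^2)$ to $L^r(\R^3)$ for $r<3r_0/2$. Derivatives of $\mathcal Ru$ are operators of the same kind applied to derivatives of $u$.

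Start from $f=0$ and treat the faces in the order $12,13,14,23,24,34$. At the face $ij$, take the residual $v_{ij}-(f_j-f_i)$. If $k<i$, the faces $ki$ and $kj$ have been treated, so the residual vanishes on $\Gamma_{ijk}$, and we extend it oddly across that edge. Across any other edge we use the reflection $u(-y)=3u(y)-2u(2y)$. These extensions are bounded in $L^r$, $H^1$ and $W^{2,p}$. Add $\mathcal R$ of the extension to $f_j$. This removes the residual on $\Gamma_{ij}$, leaves the treated faces unchanged, and preserves the constraint on the edges. After six steps we obtain $E_*$.

Finally, mollifying the functions to which $\mathcal R$ is applied gives smooth fields whose normal components converge to $v$ in $\V^\sharp$. A finite dimensional correction restores the zero means.
\end{proof}

For $X\in\mathrm{id}+\cX$, put $N_{ij}=\cof(\na X)n_{ij}$. This involves only tangential derivatives of $X$, so $N\in W^{1,p}(\Gamma)$, and $N\,d\mu$ is the vector area element of $X(\Gamma)$. Because $\na X$ is continuous,
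\begin{equation}\label{cocycle}
N_{ij}+N_{jk}+N_{ki}=0\quad\text{on }\Gamma_{ijk}.
\end{equation}
Thus the flux of any displacement satisfies the same constraint, whatever $X$ is.

Choose a smooth matrix field $\Theta$ such that $b_0=\Theta^TN(X_0)-n$ satisfies $\|b_0\|_{L^\infty}\le\eta_0$, and put $E=\Theta E_*$. The small number $\eta_0$ is fixed in the next proof and in that of Proposition \ref{jacobi}. Choose $\psi_1,\dots,\psi_m\in Y^\sharp$ dual to the $m$ means that define $\V$. We write
\[
|\xi|_*=\|E\xi\|_{W^{1,p}(\R^3)}+\|E\xi\|_{L^s(\Gamma)}.
\]

\begin{lem}\label{chart}
There are analytic functions $\gamma_l$ on $U$, vanishing at $0$, such that the diffeomorphisms
\[
\bX(q)=X_0+E\Big(q+\sum_l\gamma_l(q)\psi_l\Big)
\]
give the cells the same volumes as $X_0$. The flux
\[
T(q)\xi=N(\bX(q))\cdot\bX'(q)\xi
\]
is an analytic family of automorphisms of $\V$. For all $\eta>0$,
\begin{gather}
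|\gamma'\xi|\le C|\xi|_*,\qquad |\gamma''[\xi,\zeta]|\le C|\xi|_*|\zeta|_*,\qquad
\|T'[\xi]\zeta\|_{L^{p'}}\le C\|\xi\|_\V|\zeta|_*,\label{Tprime}\\
|\xi|_*\le\eta\|\xi\|_\V+C_\eta\|T(q)\xi\|_{L^2}.\label{weak}
\end{gather}
The forms in \eqref{Tprime} are analytic in $q$ in these norms.
\end{lem}

\begin{proof}
By \eqref{cocycle}, $T^\sharp v=N(X)\cdot Ev$ acts on $\V^\sharp$. At $X_0$ it equals $v+b_0\cdot E_*v$. The perturbation has norm at most $C\eta_0$ in $L^2$. Since $1/p+1/s=1/2$, its $H^1$ norm is at most
\[
C\eta_0\|v\|_{\V^\sharp}+C\|\na b_0\|_{L^p}\|E_*v\|_{L^s}\le 2C\eta_0\|v\|_{\V^\sharp}+C'\|v\|_{L^2}.
\]
So for small $\eta_0$ and $X$ near $X_0$, $T^\sharp$ is invertible on $\V^\sharp$ and close to the identity in the $L^2$ norm.

The derivatives of the volumes in the direction $Ev$ are the means of $T^\sharp v$. The implicit function theorem therefore gives $\gamma$. The map $\xi\mapsto\xi+\sum(\gamma_l'\xi)\psi_l$ is an isomorphism from $\V$ onto $(T^\sharp)^{-1}\V$. Hence $T$ is an automorphism of $\V$, and $T^{-1}$ is bounded in $L^2$ uniformly on $U$.

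The volumes are $\int_{\Omega_i}\det\na X$, so their first two derivatives are bounded in terms of $W^{1,p}(\R^3)$ norms. This gives the bounds on $\gamma$. The bound on $T'$ follows from $1/p'=1/2+1/s$. Ehrling's lemma and Lemma \ref{lift} give \eqref{weak}.
\end{proof}

\section{The surface tension operator}

In this section we prove elliptic estimates for the derivative of the surface energy
\[
A(q)=\sum_{i<j}\sigma_{ij}\int_{\Gamma_{ij}}|N_{ij}|\,d\mu .
\]
Note that $A''(q)$ is an analytic family of bounded forms on $\V\times\V$.

\subsection{Some basic properties}

Let $\nu$ be the outer unit conormal of a face, and let $h=\sum\sigma\nu$, summed over the three faces at an edge. Young's law is equivalent to $h=0$. With $Z=\bX'(q)\xi$, the first variation formula reads
\[
A'(q)\xi=\la\kappa,T\xi\ra+\int_{\rm edges}h\cdot Z\,d\ell,\qquad \kappa_{ij}=\sigma_{ij}H_{ij}\in L^p .
\]
The vector $h$ is normal to the edge. For $i<j<k$ we can therefore write $h\,d\ell=(g^1N_{ij}+g^2N_{jk})\,d\ell_*$, where $d\ell_*$ is the reference arc length.

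Let $\cZ^\sharp=L^p(\Gamma)\times W^{1-1/p,p}({\rm edges};\R^2)$, with no continuity required between different edges. Let $\cZ$ be the same space with $L^p_\bullet$ in place of $L^p$. These spaces embed in $(\V^\sharp)^*$ and $\V^*$ by
\[
(f,g):\ \zeta\mapsto\la f,\zeta\ra+\int_{\rm edges}(g^1\zeta_{ij}+g^2\zeta_{jk})\,d\ell_* .
\]
Then
\[
\cK(q):=T(q)^{-*}A'(q)=(\kappa(q),g(q))
\]
is analytic from $U$ to $\cZ$, and Young's law is $g(q)=0$.

At a vertex, let $\tau_e$ be the unit tangents of the four edges, pointing away from the vertex. For a face with edges $e,e'$ one has $\tau_e\times\nu_e+\tau_{e'}\times\nu_{e'}=0$. Hence, for every $q$,
\begin{equation}\label{torque}
\sum_e\tau_e\times h_e=0 .
\end{equation}
These are three independent linear relations among the eight values of $g$ at the vertex, with coefficients analytic in $q$. They define a subspace $\cZ_q\subset\cZ$ of codimension $3n_v$, where $n_v$ is the number of vertices, and $\cK(q)\in\cZ_q$.

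Fix a projection $\pi$ of $\cZ$ onto $\cZ_{q=0}=:\cZ_0$ which acts only on the edge component. It maps $\cZ_q$ isomorphically onto $\cZ_0$ for $q\in U$. We put $\hat\cK=\pi\cK=(\kappa,\hat g)$. Then $\hat g$ and $g$ vanish together, and to the same order along curves.

\begin{prop}\label{jacobi}
Let $p$ be close enough to $2$, depending only on the tensions.
\begin{itemize}
\item[(i)] For $q\in U$, $\hat\cK'(q):Y\to\cZ_0$ is Fredholm of index zero, and
\begin{equation}\label{ell}
\|y\|_Y\le C\big(\|\hat\cK'(q)y\|_\cZ+\|y\|_\V\big).
\end{equation}
The same estimate holds for averages of $\hat\cK'$ over $U$.
\item[(ii)] The operator $K(q)\xi=T^{-*}\big(A''(q)\xi-T'[\xi]^*\kappa(q)\big)$ is analytic in $q$ with values in $\cL(\V,\V^*)$, and
\begin{equation}\label{garding}
\la K(q)T(q)^{-1}w,w\ra\ge c\|w\|_\V^2-C\|w\|_{L^2}^2 .
\end{equation}
If $g(q)=0$, then $K(q)=\cK'(q)$ on $Y$, and this operator maps $Y$ into $\cZ_q$.
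\end{itemize}
\end{prop}

\subsection{The principal part}

With $N=N(X_0)$, and identifying $\Gamma_{ij}$ with $X_0(\Gamma_{ij})$, define
\[
\la\cK_{\rm pr}y,\zeta\ra=\sum_{i<j}\sigma_{ij}\int_{X_0(\Gamma_{ij})}|N|^{-2}\na y\cdot\na\zeta\,dS .
\]
Comparing \eqref{cocycle} with Young's law, we see that at a vertex the six numbers $|N_{ij}|$ are proportional to the $\sigma_{ij}$. So the $N_{ij}$ are the edges of a tetrahedron determined up to similarity by the tensions. The same is then true of the tangent cone $\mathcal C$. Up to a constant factor, the frozen form on $\mathcal C$ is $\sum\sigma_{ij}^{-1}\int\na y\cdot\na\zeta$.

The cone $\mathcal C$ meets the unit sphere in a net of six arcs, each shorter than $\pi$, which join four nodes. Let $\mathsf A$ be the self-adjoint operator on the net given by the form $\sum\sigma_{ij}^{-1}\int|y_{ij}'|^2$, in $L^2$ with the weights $\sigma_{ij}^{-1}$, under the constraint $y_{ij}+y_{jk}+y_{ki}=0$ at the nodes. For equal tensions, the eigenvalue $1$ below was analyzed in \cite{CES}.

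\begin{lem}\label{spec}
The operator $\mathsf A$ has no eigenvalue in $(0,1)$, and $1$ is an eigenvalue of multiplicity three.
\end{lem}

\begin{proof}
Orient the arc $ij$ as part of the boundary of the $i$-th spherical triangle. Then $\chi=\sigma_{ij}^{-1}y_{ij}'$ is unchanged when $i$ and $j$ are exchanged. If $\mathsf Ay=\lambda^2y$ with $\lambda>0$, the natural boundary condition says that $\chi$ is continuous at the nodes. The constraint on $y$ becomes $\sum\sigma\p_\nu\chi=0$. This identifies the positive spectrum of $\mathsf A$, with multiplicities, with that of the form $\sum\sigma\int|\chi'|^2$ on continuous functions, in $L^2$ with the weights $\sigma$.

Consider $\mathsf b(\chi)=\sum\sigma\int(|\chi'|^2-\chi^2)$. Since the arcs are shorter than $\pi$, $\mathsf b$ is positive definite on functions vanishing at the nodes. The $\mathsf b$-orthogonal complement of these functions consists of the solutions of $\chi''+\chi=0$ on the arcs, and has dimension four. By Young's law, the three coordinate functions of $\R^3$ lie in the kernel of $\mathsf b$. Since $\mathsf b(1)<0$, the form has index one and nullity three. Thus $0$ is the only eigenvalue below $1$.
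\end{proof}

Let $\lambda_*>1$ be the square root of the first eigenvalue above $1$. From now on we require $\beta:=2-2/p<\lambda_*$ at all vertices. Note that $\beta>1$.

\begin{lem}\label{index}
The operator $\cK_{\rm pr}+1:Y^\sharp\to\cZ^\sharp$ is injective, and its range has codimension $3n_v$.
\end{lem}

\begin{proof}
The operator is an isomorphism from $\V^\sharp$ to its dual. Let $\cZ^\circ\subset\cZ^\sharp$ consist of the data whose edge component vanishes at the vertices. We first show that the weak solution $y$ with data in $\cZ^\circ$ belongs to $Y^\sharp$.

\smallskip\noindent{\bf Step 1.} Away from the vertices.

Near an edge, fold the three faces onto one half-plane and eliminate $y_{ki}$. This gives a strongly elliptic $2\times2$ system in divergence form, with $W^{1,p}$ coefficients and natural boundary conditions. The standard local $W^{2,p}$ regularity and estimates \cite{ADN} apply there, and in the interior of the faces.

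\smallskip\noindent{\bf Step 2.} The frozen problem at a vertex.

On a plane sector, any normal derivatives in $W^{1-1/p,p}$ that vanish at the corner are attained by a $W^{2,p}$ function with zero boundary values \cite[\S1.5.2]{Gr}. So we may assume that the edge data vanish. After a cutoff, we have $-\Delta y=f$ near the vertex, with $f\in L^p$ of compact support.

In the variable $\varrho=\log r$ the equation is $-\p_\varrho^2y+\mathsf Ay=F$, where $F=e^{2\varrho}f$ and $e^{-\beta\varrho}F\in L^p(\R;L^p({\rm net}))$. Let $\Pi_\lambda$ be the eigenprojection of $\mathsf A$ for $\lambda^2$. By Lemma \ref{spec}, a fundamental solution is
\[
G(\varrho)=\sum_{\lambda\ge\lambda_*}\frac{e^{-\lambda|\varrho|}}{2\lambda}\Pi_\lambda-\mathbf 1_{\varrho>0}\big(\varrho\,\Pi_0+\sinh\varrho\ \Pi_1\big).
\]
Since $1<\beta<\lambda_*$, the function $e^{-\beta\varrho}\|G(\varrho)\|$ is integrable. Thus $y^*=G*F$ satisfies $e^{-\beta\varrho}y^*\in L^p(\R;L^2({\rm net}))$. Apply the estimates of Step 1 on dyadic annuli and sum their $p$-th powers. This gives $r^{j-2}\na^jy^*\in L^p$ for $j\le2$.

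Near the vertex, $y-y^*$ is an $H^1$ solution of the homogeneous problem, so it is a sum of terms $r^\lambda y_\lambda$ with $\lambda\ge0$. The terms with $\lambda=0,1$ are affine on each face. The rest is $O(r^{\lambda_*})$ in $L^2({\rm net})$, and lies in $W^{2,p}$ by the same dyadic estimates. Hence $y\in W^{2,p}$. This is Kondratiev's argument \cite{Ko}.

\smallskip\noindent{\bf Step 3.} Variable coefficients.

Localize with a cutoff equal to one near the vertex. By Step 1, the new data again lie in $\cZ^\circ$. In the coordinates of Lemma \ref{lift}, followed by a linear map, the coefficients differ from the frozen ones by a matrix $\mathsf a\in W^{1,p}$ with $\mathsf a(0)=0$. Cut off at a small scale, $\mathsf a$ is small in $W^{1,p}$. The perturbation is then small both from $H^1$ to its dual and from $W^{2,p}$ to $\cZ^\circ$. By Step 2 and the closed graph theorem, the Neumann series converges in both settings. So $y\in Y^\sharp$.

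\smallskip\noindent{\bf Step 4.} The codimension.

The range contains $\cZ^\circ$, which has codimension $8n_v$. The eight values at a vertex of the edge component of $\cK_{\rm pr}y$ depend only on the linear part of $y$ there. The possible linear parts have twelve slopes subject to four constraints, so they form a space of dimension eight. Those with zero edge component form the eigenspace of $\mathsf A$ for the eigenvalue $1$. By Lemma \ref{spec}, the attainable values at each vertex form a space of dimension five.
\end{proof}

\noindent{\bf Proof of Proposition \ref{jacobi}.}
The analyticity of $K$ follows from \eqref{Tprime}. If $g(q)=0$, differentiating $T^*\cK=A'$ gives $\cK'=K$, and differentiating \eqref{torque} shows that the range lies in $\cZ_q$. The remaining assertions are stable under small perturbations, so it suffices to prove them at $q=0$.

Let $Z=\bX'(0)y$ and $\omega=\bn\cdot\na Z$, the gradient being tangential. The variation of $\bn$ is $-\omega$, and that of $H$ is $-\dv\omega+O(|\na^2X_0||\na Z|)$. Since $h=0$ at $q=0$, the variation of $h$ is $\sum\sigma(\omega\cdot\nu)\bn$. An integration by parts gives, for some $b\in L^p$,
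\begin{equation}\label{linK}
\la\cK'(0)y,\zeta\ra=\sum_{i<j}\sigma_{ij}\int|N|^{-2}(N\cdot\na Z)\cdot\na\zeta\,dS+\int(b\cdot\na Z)\zeta\,d\mu .
\end{equation}
We have $N\cdot\na Z=\na(Ty)-\na N\cdot Z$. Take $\zeta=Ty$. The terms other than $\la\cK_{\rm pr}\zeta,\zeta\ra$ are bounded by $C\|y\|_\V(|y|_*+\|\zeta\|_{L^s})$. With \eqref{weak}, this proves \eqref{garding}.

Next, $N\cdot\na Z=\na y+b_0\cdot\na E_*y$, up to terms of order zero in $E_*y$ with $W^{1,p}$ coefficients and an operator of finite rank. By \eqref{linK} and Ehrling's lemma,
\[
\|(\cK'(0)-\cK_{\rm pr})y\|_\cZ\le C\eta_0\|y\|_Y+C'\|y\|_{L^2},
\]
with $C$ independent of $\Theta$. By Lemma \ref{index}, $\cK_{\rm pr}:Y^\sharp\to\cZ^\sharp$ has index $-3n_v$. Restricting to $Y$ and passing to the quotient $\cZ$ change the index by $-m$ and $+m$. For small $\eta_0$ we obtain \eqref{ell} along the whole segment from $\cK_{\rm pr}$ to $\cK'(0)$, so $\cK'(0):Y\to\cZ$ has index $-3n_v$. Its range lies in $\cZ_0$, which has codimension $3n_v$. This proves (i). \qed

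\section{The inertial force and the linearized system}

We now study the term $P$ in \eqref{abs}. Potentials are pulled back to the reference cells and taken modulo constants. In $\Omega_0$ they belong to $\dot H^1$, and their other norms are taken on a fixed ball larger than $B_0$.

\subsection{Elliptic estimates in the cells}

For $X=\bX(q)$, let $a=\det(\na X)\,\na X^{-1}\na X^{-T}\in W^{1,p_1}_{\rm loc}$. For a flux $v$ with zero means, define $\phi=\Phi(q)v$ by
\begin{equation}\label{neu}
\int_{\Omega_i}a\na\phi_i\cdot\na\theta\,dx=\sum_j\int_{\Gamma_{ij}}v_{ij}\theta\,d\mu\qquad\text{for all }\theta .
\end{equation}

\begin{lem}\label{neumann}
If $p$ is close enough to $2$, depending only on the tensions, then $\Phi(q)$ is analytic in $q$ with values in $\cL(\V,W^{2,p}\cap W^{1,s})$.
\end{lem}

\begin{proof}
Near each boundary point, a reference cell is a half-space, a quarter-space or an octant in suitable coordinates. After freezing $a$ at $q=0$ and making a linear change of variables, we obtain the Laplacian near a point of a parallelepiped $D$. Finitely many parallelepipeds suffice, and they are determined by the tensions. We need two facts about the Neumann problem in $D$.

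First, in a bounded convex domain, data in $(W^{1,r'})^*$ with mean zero give a solution in $W^{1,r}$, for every $1<r<\infty$ \cite[Theorem 1.2]{GS}.

Second, if $\Delta\phi\in L^p(D)$ and $\p_n\phi\in W^{1-1/p,p}$ on each face, then $\phi\in W^{2,p}(D)$ for $p>2$ close to $2$. To see this, use the three independent normals to choose $W\in W^{1,p}(D)$ with the same normal components as $\na\phi$. The field $u=\na\phi-W$ is tangent to $\p D$, and $\dv u,\curl u\in L^p$. On a bounded convex domain, a tangent $L^2$ field with divergence and curl in $L^2$ belongs to $H^1$ \cite[Theorem 2.17]{ABDG}. Since the faces are flat,
\[
\int_D\na u:\na u'=\int_D(\dv u\,\dv u'+\curl u\cdot\curl u')
\]
for all tangent $u'\in H^1$. Map $D$ linearly onto a cube and reflect $u$ across the faces as a vector field. We obtain a periodic solution of a strongly elliptic system with bounded measurable coefficients, whose right side is the divergence of an $L^p$ field. Meyers' estimate \cite[Chapter V]{Gi} gives $u\in W^{1,p}$ for $p$ close to $2$.

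Now $\V\subset L^s(\Gamma)\cap W^{1-1/p,p}(\Gamma)$, and $a-a(x_0)$, cut off at a small scale around $x_0$, is small in $W^{1,p_1}$. Localization and a Neumann series give first $\phi\in W^{1,s}$, by raising the exponent finitely many times, and then $\phi\in W^{2,p}$. The argument also allows a term $\int G\cdot\na\theta$ on the right of \eqref{neu}, with $G\in W^{1,p}\cap L^s$ supported in $\overline{B_0}$. Taking $G=(a(0)-a(q))\na\phi$ gives the analyticity in $q$.
\end{proof}

This fixes $p_*$. The added mass operator is $M(q)v=[\rho\,\Phi(q)v]$, so that
\[
\la M(q)v,v\ra=\sum_i\rho_i\int_{\Omega_i}a\na\phi_i\cdot\na\phi_i .
\]
Let $\cH$ be the completion of $\V$ for this norm at $q=0$. By \eqref{neu}, the norms for different $q\in U$ are uniformly equivalent. Thus $M(q):\cH\to\cH^*$ is analytic, symmetric and coercive.

The dual $\cH^*$ consists of the jumps $[\rho\theta]$ with $\theta_i\in H^1$. It embeds compactly and densely in $L^p_\bullet$, because $p<4$ and every face bounds a cell of positive density. The $L^2$ fluxes with zero means embed in $\cH$. By Ehrling's lemma, we may replace $L^2$ by $\cH$ in \eqref{weak} and \eqref{garding}.

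\subsection{The inertial force}

The kinetic energy and the inertial force are
\[
L(q,\dot q)=\tfrac12\la MT\dot q,T\dot q\ra,\qquad I=\tfrac d{dt}L_{\dot q}-L_q .
\]
With $\phi=\Phi(q)T\dot q$ and $u=\na X^{-T}\na\phi$, the Bernoulli term in reference variables is
\begin{equation}\label{defP}
P=\big[\rho\big(\p_t\phi-X_t\cdot u+\tfrac12|u|^2\big)\big].
\end{equation}
With these definitions, \eqref{abs} is an identity in $\cZ$ and is equivalent to \eqref{euler}.

\begin{prop}\label{inertia}
\begin{itemize}
\item[(i)] We have $P=MTq_2+Q(q)(q_1,q_1)$, where $Q$ is an analytic family of bounded symmetric bilinear maps $\V\times\V\to\cH^*$.
\item[(ii)] We have $I=T^*P$.
\item[(iii)] The second derivatives of $L$ with respect to $(q,\dot q)$ are bounded bilinear forms for the norm $|\cdot|_*$. They are analytic in $q\in U$ and polynomial in $\dot q\in Y$.
\item[(iv)] The partial derivative $P_q$ is analytic on $U\times Y\times Y$ with values in $\cL(\V,\V^*)$. For $q_1,q_2$ bounded in $Y$ and all $\eta>0$,
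\begin{equation}\label{Pq}
\|P_q[y]\|_{L^p_\bullet}\le\eta\|y\|_Y+C_\eta\|y\|_\V .
\end{equation}
\end{itemize}
\end{prop}

\begin{proof}
(i) Let $q_1\in\V$. Then $u$ and $X_t$ belong to $W^{1,p}\cap L^s$, and the product of two such functions belongs to $H^1$. Next, $\p_t\phi-\Phi Tq_2$ solves a Neumann problem with data
\[
\theta\mapsto\int_{\p\Omega_i}\theta\,T'[q_1]q_1\,d\mu-\int_{\Omega_i}a'[q_1]\na\phi\cdot\na\theta .
\]
This functional is bounded on $H^1$, because $T'[q_1]q_1\in L^{p'}\subset L^{4/3}$, $a'[q_1]\in L^p$ and $\na\phi\in L^s$.

(ii) We use Luke's principle \cite{Lu}. The action $\int L\,dt$ is the stationary value, attained at $\theta=\phi$, of
\[
\int\Big(\la[\rho\theta],T\dot q\ra-\frac12\sum_i\rho_i\int_{\Omega_i}a\na\theta\cdot\na\theta\Big)dt .
\]
By the transport formula this equals $-\int\sum\rho_i\int_{\Omega_i(t)}(\p_t\theta+\frac12|\na\theta|^2)\,dx\,dt$ in physical variables, up to terms that are unaffected by variations of compact support. By stationarity, we may vary $q$ while keeping an extension of $\phi$ fixed in physical variables. The integrand is in $H^1$ by (i), so the variation in a direction $\xi$ is $-\int\la P,T\xi\ra\,dt$.

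(iii) Let $v=T\dot q$, and let $\delta,\delta'$ be two variations of $(q,\dot q)$. Then
\[
\delta\delta'L=\la[\rho\phi],\delta\delta'v\ra+\sum_i\rho_i\int_{\Omega_i}\Big(a\na\delta\phi\cdot\na\delta'\phi-\frac12(\delta\delta'a)\na\phi\cdot\na\phi\Big).
\]
By Piola's identity, the right side of \eqref{neu} is $\int_{\Omega_i}\cof(\na X):\na(\theta X_t)$. Thus all terms are volume integrals. By \eqref{Tprime}, first variations of $X$ and $X_t$ are bounded in $W^{1,p}(\R^3)$, and second variations in $\cX$, in terms of $|\cdot|_*$. The bound on $\na\delta\phi$ in $L^2$, and the bounds on the other two terms, follow from $\phi\in W^{1,s}\subset L^\infty$ and $1/p+1/s=1/2$.

(iv) By (ii), $T^*P_q[\xi]=I_q[\xi]-T'[\xi]^*P$. The first term is controlled by (iii), and the second by \eqref{Tprime}, since $P\in L^p_\bullet$. By (i), $P_q$ is also bounded from $Y$ to $\cH^*$. Ehrling's lemma for $\cH^*\subset L^p_\bullet\subset\V^*$ gives \eqref{Pq}.
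\end{proof}

\subsection{The linearized system}

Let $q(t)$ be a smooth curve in $U$, not necessarily a solution. We linearize $I+A'$ along it and use the flux as the unknown:
\[
\mathbf Lw=T^{-*}\big(DI[\xi]+A''\xi\big),\qquad w=T\xi .
\]
Here $DI[\xi]=I_q\xi+I_{q_1}\xi_t+I_{q_2}\xi_{tt}$.

\begin{lem}\label{structure}
We have $\mathbf L=M\p_t^2+B\p_t+S+\tilde B$. The operators $B,\tilde B$ are bounded from $\V$ to $\cH^*$. The operator $S$ is symmetric, and $S,\dot S$ are bounded from $\V$ to $\V^*$. Moreover
\begin{equation}\label{sym}
\la Bz,z\ra=\la\dot Mz,z\ra,\qquad \la Sw,w\ra\ge c\|w\|_\V^2-C\|w\|_\cH^2 .
\end{equation}
The constants depend only on bounds for $q_1,q_2,q_3$ in $Y$.
\end{lem}

\begin{proof}
Put $J=\dot TT^{-1}\in\cL(\V)$. By Proposition \ref{inertia}, $\mathbf L=M\p_t^2+B\p_t+B^0$, where
\[
B=2Q(q_1,T^{-1}\cdot)-2MJ\in\cL(\V,\cH^*),
\]
and $B^0\in\cL(\V,\V^*)$ is analytic in $(q,q_1,q_2)$.

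Up to sign, $\mathbf L$ is the second variation of the action $\int(L-A)\,dt$, so it is formally self-adjoint. Comparing it with its formal adjoint gives
\[
B+B^*=2\dot M,\qquad B^0-(B^0)^*=\dot B-\ddot M .
\]
We take $\tilde B=\frac12(\dot B-\ddot M)$ and $S=B^0-\tilde B$. Finally, with $\xi=T^{-1}w$,
\[
\la Sw,w\ra=\la K\xi,w\ra+\la\kappa,T'[\xi]\xi\ra+\la I_q\xi,\xi\ra+O(\|w\|_\V\|w\|_\cH).
\]
The two middle terms are $O(\|\xi\|_\V|\xi|_*)$. Now \eqref{weak} and \eqref{garding} give \eqref{sym}.
\end{proof}

\section{Uniform estimates for a regularized system}

We construct solutions through a regularization which is an ordinary differential equation in $Y$ and preserves Young's law exactly.

\subsection{The regularized system}

Fix compatible data, with formal solution $\sum q_j^0t^j/j!$. By Borel's lemma, choose $\bar\kappa\in C^\infty([0,1];L^p)$ whose Taylor series at $0$ is that of $\kappa$ along the formal solution. We can arrange that its $C^8$ norm is controlled by $\|q_j^0\|_Y$, $j\le8$. For small $\eps>0$ put
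\[
\delta=\eps^2,\qquad \mathcal D=\p_t+\delta\p_t^2,
\]
and consider
\begin{equation}\label{reg}
P+\hat\cK(q)+\eps\mathcal D\hat\cK(q)=\eps\mathcal D\bar\kappa,\qquad (q,q_t)|_{t=0}=(q_0^0,q_1^0).
\end{equation}

\begin{lem}\label{ode}
There is $\lambda_0$ such that, for $\lambda\ge\lambda_0$ and $q\in U$, the operator $K+\lambda MT$ is an isomorphism from $\V$ to $\V^*$. If $g(q)=0$, it is also an isomorphism from $Y$ to $\cZ_q$.

For $\eps^{-3}\ge\lambda_0$, \eqref{reg} has a smooth local solution. It satisfies $g(q(t))=0$ and $q_j(0)=q_j^0$ for all $j$. It can be continued as long as $q$ stays in $\frac34U$ and $q_1,q_2$ stay bounded in $Y$.
\end{lem}

\begin{proof}
The first assertion follows from \eqref{garding} and the Lax--Milgram lemma. Since $MT:Y\to L^p_\bullet$ is compact, the second follows from Proposition \ref{jacobi}.

The coefficient of $q_2$ in \eqref{reg} is $\pi(\eps^3\cK'+MT):Y\to\cZ_0$. It is invertible at any point where $g=0$, and hence nearby. So \eqref{reg} is an ordinary differential equation with a smooth vector field.

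The edge component of \eqref{reg} is $(1+\eps\mathcal D)\hat g=0$. By compatibility $\hat g=\p_t\hat g=0$ at $t=0$, so $g\equiv0$. The formal solution of \eqref{abs} also solves \eqref{reg} formally, so the Taylor series agree. Under the stated bounds, $(q,q_1)$ converges at the end of the interval to a point with $g=0$, from which we can restart.
\end{proof}

\subsection{Uniform estimates}

\begin{prop}\label{energy}
Let $k\ge6$. Let $q$ be the solution of \eqref{reg} on $[0,t_1]$, $t_1\le1$, with values in $U$, and suppose that $\|q_j\|_Y\le\Lambda$ for $j\le k-2$. Then
\[
\sup_{[0,t_1]}\|q_{k-1}\|_Y\le C\qquad\text{for }\eps\le\eps_k .
\]
Here $C$ and $\eps_k$ depend only on $k$, $\Lambda$, $\|q_j^0\|_Y$ for $j\le k+2$, and $\|\bar\kappa\|_{C^{k+2}}$.
\end{prop}

\begin{proof}
We write $\lesssim$ for inequalities with such constants. Since $g=0$, we have $\hat\cK=\cK=\kappa$ along the solution. Recall that $J=\dot TT^{-1}$, and define
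\[
w=Tq_k,\qquad z=w_t+kJw,\qquad \cN(t)=1+\sup_{[0,t]}\big(\|w\|_\V+\|z\|_\cH\big).
\]
Then $Tq_{k+1}=z-(k+1)Jw$, so $\|Tq_{k+1}\|_\cH\lesssim\cN$. The operator $J$ is bounded on $\V$, but we do not know that it is bounded on $\cH$. This is why we use $z$ in place of $w_t$.

By the chain rule, all terms below are multilinear in $q_1,q_2,\dots$, with indices that sum to at most $k+3$. Since $k\ge6$, at most one index in each term exceeds $k-2$.

\smallskip\noindent{\bf Step 1.} The estimate of $q_{k-1}$ in $Y$.

Integration in time gives $\|q_{k-1}\|_\V\lesssim\cN$. In $P_{k-1}$, the derivative $q_{k+1}$ occurs only in $MTq_{k+1}$. The derivatives $q_k$ and $q_{k-1}$ occur through operators in $\cL(\V,\cH^*)$, except in the term $P_q[q_{k-1}]$. By \eqref{Pq},
\[
\|P_{k-1}\|_{L^p_\bullet}\le\eta\|q_{k-1}\|_Y+C_\eta\cN .
\]
For $\eps<1/4$ we have $1+\eps\mathcal D=(1+\alpha\p_t)(1+\alpha'\p_t)$ with $0<\alpha,\alpha'<\eps$. Each factor can be inverted with a uniform bound in the supremum norm. Differentiating \eqref{reg} $k-1$ times, we get
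\[
\sup_{[0,t]}\|\kappa_{k-1}\|_{L^p_\bullet}\lesssim1+\sup_{[0,t]}\|P_{k-1}\|_{L^p_\bullet}.
\]
Also $\kappa_{k-1}=\hat\cK'(q)q_{k-1}+O(1)$ in $\cZ$. Using \eqref{ell} and taking $\eta$ small, we obtain
\begin{equation}\label{step1}
\|q_{k-1}\|_Y+\|\kappa_{k-1}\|_{L^p_\bullet}\lesssim\cN .
\end{equation}

\smallskip\noindent{\bf Step 2.} The high derivatives of $\kappa$.

Differentiating $T^*\kappa=A'$ $k$ times gives $\kappa_k=Kq_k+r$, where
\[
T^*r=\big(\p_t^kA'-A''q_k\big)-\sum_{i=1}^{k-1}\binom kiT_i^*\kappa_{k-i}-\big(T_k-T'[q_k]\big)^*\kappa .
\]
No derivative of $q$ above $q_{k-1}$ occurs here. We claim that
\begin{equation}\label{step2}
\|r\|_{\V^*}+\|r_t\|_{\V^*}\lesssim\cN,\qquad \|r_{tt}\|_{\V^*}\lesssim\cN+\|z\|_\V .
\end{equation}
The derivatives of $A$ admit one argument in $\V$ besides the test function, which handles the first bracket. For a product $T_i^*\kappa_j$ with $j\le k-1$, we use $\kappa_j\in L^p_\bullet$, \eqref{Tprime} and \eqref{step1}. This allows $q_k$ or $q_{k+1}$ in $T_i$ to be measured in $\V$. The last bracket is treated in the same way.

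If $j\ge k$, then $i\le2$, and $T_i$ is bounded on $\V$. We then use in turn
\[
\|\kappa_k\|_{\V^*}\lesssim\cN,\qquad \|\kappa_{k+1}\|_{\V^*}\lesssim\cN+\|q_{k+1}\|_\V ,
\]
which follow from the bounds on $r$ and on $r_t$ respectively. This proves \eqref{step2}.

\smallskip\noindent{\bf Step 3.} The equation for $z$.

Let $\xi=q_k$. By Proposition \ref{inertia},
\[
P_k=MT\xi_{tt}+2Q(q_1,\xi_t)+P_q[\xi]+k\,\p_t(MT)\xi_t+\hat B\xi+\tilde r .
\]
Here $\hat B$ is bounded from $\V$ to $\cH^*$, and $\tilde r$ contains no derivative above $q_{k-1}$. In $\tilde r_t$, a factor $q_k$ occurs either as an argument of $MT$, $Q$ or their derivatives, or as a direction of differentiation in $q$. Parts (i) and (iv) of that proposition and \eqref{step1} give $\|\tilde r\|_{\V^*}+\|\tilde r_t\|_{\V^*}\lesssim\cN$.

From $I=T^*P$ and the definition of $K$,
\[
MT\xi_{tt}+2Q(q_1,\xi_t)+P_q[\xi]+K\xi=\mathbf Lw-T^{-*}T'[\xi]^*(P+\kappa).
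\]
By \eqref{reg}, $P+\kappa=-\eps\mathcal D(\kappa-\bar\kappa)$ is $O(\eps)$ in $L^p_\bullet$. So the last term is $O(\eps\cN)$ in $\V^*$. Next,
\[
\p_t(MT)\xi_t=(\dot M+MJ)(w_t-Jw),\qquad Mw_{tt}+kMJw_t=Mz_t-kM\dot Jw .
\]
Finally, put $\tilde K=KT^{-1}$ and $\zeta=z+\delta z_t$. By \eqref{step2},
\[
\|\mathcal D\kappa_k-\tilde K\zeta\|_{\V^*}\lesssim\cN+\delta\|z\|_\V .
\]
Applying $\p_t^k$ to \eqref{reg} and using Lemma \ref{structure}, we arrive at
\begin{equation}\label{eqz}
Mz_t+(B+k\dot M)z+Sw+\eps\tilde K\zeta=f+b+e,
\end{equation}
where $f=-r-\tilde r$ and
\[
\|f\|_{\V^*}+\|f_t\|_{\V^*}+\|b\|_{\cH^*}\lesssim\cN,\qquad \|e\|_{\V^*}\lesssim\eps\big(\cN+\delta\|z\|_\V\big).
\]

\smallskip\noindent{\bf Step 4.} The energy estimate.

We pair \eqref{eqz} with $\zeta$. With this multiplier, the regularizing term has a sign although $\tilde K$ is not symmetric. Below, $c>0$ denotes small constants independent of $\eps$.

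\smallskip\noindent$\bullet$ {\bf The inertial terms.} We have
\[
\la Mz_t,\zeta\ra\ge\tfrac12\tfrac d{dt}\la Mz,z\ra+c\delta\|z_t\|_\cH^2-C\cN^2 .
\]
By \eqref{sym}, $|\la(B+k\dot M)z,z\ra|\lesssim\cN^2$. Moreover, for any $\eta>0$,
\[
\delta|\la(B+k\dot M)z,z_t\ra|+|\la b,\zeta\ra|\le\eta\delta\|z_t\|_\cH^2+C_\eta\big(\cN^2+\delta\|z\|_\V^2\big).
\]

\noindent$\bullet$ {\bf The potential terms.} Since $z=w_t+kJw$, $J\in\cL(\V)$ and $S$ is symmetric,
\[
\la Sw-f,\zeta\ra=\frac d{dt}\Big(\frac12\la Sw,w\ra-\la f,w\ra+\delta\la Sw-f,z\ra\Big)+O\big(\cN^2+\delta\|z\|_\V^2\big).
\]

\noindent$\bullet$ {\bf The regularizing terms.} By \eqref{garding},
\[
\eps\la\tilde K\zeta,\zeta\ra-\la e,\zeta\ra\ge c\eps\|\zeta\|_\V^2-C\cN^2-C\eps\delta^2\big(\|z_t\|_\cH^2+\|z\|_\V^2\big),
\]
and $\|\zeta\|_\V^2\ge\|z\|_\V^2+\delta\frac d{dt}\|z\|_\V^2$.

\smallskip
Since $\delta=\eps^2$, for small $\eta$ and $\eps$ the errors in $\|z\|_\V^2$ and $\|z_t\|_\cH^2$ are absorbed by $c\eps\|z\|_\V^2+c\delta\|z_t\|_\cH^2$. Integration in time gives
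\[
\frac12\la Mz,z\ra+\frac12\la Sw,w\ra-\la f,w\ra+\delta\la Sw-f,z\ra+c\eps\delta\|z\|_\V^2\lesssim1+\int_0^t\cN^2 .
\]
We have $\|f\|_{\V^*}+\|w\|_\cH\lesssim1+\int_0^t\cN$, and
\[
\delta|\la Sw-f,z\ra|\le c\eps\delta\|z\|_\V^2+C\eps\cN^2 .
\]
With \eqref{sym}, it follows that $\cN(t)^2\lesssim1+\eps\cN(t)^2+\int_0^t\cN^2$. For small $\eps$, Gronwall's lemma gives $\cN\lesssim1$, and \eqref{step1} concludes the proof.
\end{proof}

\section{Local existence and uniqueness for the nonlinear system}

We now remove the regularization and compare two solutions.

\smallskip\noindent{\bf Proof of Theorem \ref{T1}.}

\smallskip\noindent{\bf Step 1.} Existence.

Let $\Lambda=1+\max_{j\le4}\|q_j^0\|_Y$. As long as the solution $q^\eps$ of \eqref{reg} stays in $\frac34U$ and $\|q^\eps_j\|_Y\le\Lambda$ for $j\le4$, Proposition \ref{energy} with $k=6$ bounds $q^\eps_5$ in $Y$. By integration in time and Lemma \ref{ode}, these conditions persist on an interval $[0,t_*]$ independent of $\eps$. Its length depends only on $\|q_j^0\|_Y$, $j\le8$. Induction on $k$ in Proposition \ref{energy} then bounds every $q^\eps_j$ in $Y$ on $[0,t_*]$, for $\eps$ small depending on $j$.

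The embedding $Y\subset\V$ is compact and $Y$ is reflexive. So a subsequence converges in $C^j([0,t_*];\V)$ for every $j$, and the limit $q$ belongs to $C^\infty([0,t_*];U)$.

By Proposition \ref{inertia}(iii), on bounded subsets of $U\times Y\times Y$ the map $I+A'$ is Lipschitz from $\V^3$ to $\V^*$. Along $q^\eps$ it equals $T^*(P+\kappa)=O(\eps)$. Hence $q$ solves \eqref{abs}. The regularity of the velocities follows from Lemma \ref{neumann}.

\smallskip\noindent{\bf Step 2.} Uniqueness.

Let $q,\tilde q$ be two solutions and $d=\tilde q-q$. Write $P+\hat\cK=0$ for both and subtract. Using \eqref{ell} for an average of $\hat\cK'$, Proposition \ref{inertia}(i) and \eqref{Pq}, we get
\begin{equation}\label{diff}
\|d\|_{C^0(Y)}\le C\|d\|_{C^2(\V)} .
\end{equation}
Here and below the norms are taken on $[0,t]$, and $C$ does not depend on $t\le t_*$.

Suppose that the data agree. Then the Taylor series agree, so $d$ extends smoothly by zero to negative times. By Taylor's formula for $I+A'$, the flux $w=T(q)d$ satisfies
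\[
\mathbf Lw=f,\qquad \|f\|_{C^1(\V^*)}\le C\|d\|^2_{C^3(Y)} .
\]
Pair this equation with $w_t$, and integrate the term $\la f,w_t\ra$ by parts. Lemma \ref{structure} and Gronwall's lemma give
\[
x(t):=\|d\|_{C^0(\V)}\le C\|d\|_{C^3(Y)}^2 .
\]
All time derivatives of $d$ are bounded in $Y$. By \eqref{diff} and interpolation on $(-\infty,t]$,
\[
\|d\|_{C^3(Y)}\le C\|d\|_{C^0(Y)}^{9/10}\le C\|d\|_{C^2(\V)}^{9/10}\le Cx(t)^{3/4}.
\]
So $x(t)\le Cx(t)^{3/2}$. Since $x$ is continuous and $x(0)=0$, it vanishes identically.

\smallskip\noindent{\bf Step 3.} Dependence on the data.

If each $q_j^0$ converges along a sequence of data, Borel's construction and all the bounds of Step 1 are uniform along the sequence. By compactness and Step 2, the solutions converge in $C^j([0,t_*];\V)$ for every $j$. Estimate \eqref{diff} and interpolation in time give convergence in $C^j([0,t_*];Y)$. \qed

\section{Appendix. Density of the compatible data}

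For linear hyperbolic boundary value problems, the approximation of data by more compatible ones goes back to \cite{RM}. Here we gain one order at a time by means of the following observation.

\begin{lem}\label{dense}
Let $\Xi$ be a $C^1$ map from an open subset of a product $A_1\times A_2$ of Banach spaces to a Banach space. Suppose that $\Xi(x)=0$, that $D\Xi(x)$ is onto, and that $D_1\Xi(x)$ is Fredholm. If $A_2'$ is a dense subspace of $A_2$, then $x$ is a limit of zeros of $\Xi$ in $A_1\times A_2'$.
\end{lem}

\begin{proof}
Choose a finite dimensional $W\subset A_2'$ such that $D\Xi(x)$ is onto on $A_1\times W$. Its kernel there has finite dimension. For $x_2'\in A_2'$ close to $x_2$, the implicit function theorem gives a zero close to $x$ in $A_1\times(x_2'+W)$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{T2}.}
In this proof $q_0,q_1,\dots$ are independent variables, and $P_j,\cK_j,\hat\cK_j$ are the formal time derivatives at $t=0$. For $k\ge1$, consider
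\[
\Xi_k(q_0,\dots,q_{k-1};q_k,v)=(P_j+\hat\cK_j)_{0\le j\le k-1},
\]
where $Tq_{k+1}$ is replaced by $v$ in $P_{k-1}$. By Proposition \ref{inertia}(i), $\Xi_k$ is analytic from $U\times Y^{k-1}\times\V\times\cH$ to $(\cZ_0)^k$.

\smallskip\noindent{\bf Step 1.} The map $\Xi_k$ is a submersion at its zeros.

At a zero we have $g(q_0)=0$. The derivative in $(q_0,\dots,q_{k-1})$ is the sum of a triangular operator with diagonal $\hat\cK'(q_0)$ and an operator with values in $(\cH^*)^k$, which is compact. So it is Fredholm. The range of $D\Xi_k$ is therefore closed, and it suffices to show that it is dense.

By Lemma \ref{ode}, $\hat g'(q_0)$ maps $Y$ onto the edge components of $\cZ_0$. Its kernel contains $(K+\lambda_0MT)^{-1}L^p_\bullet$, so it is dense in $\V$. Hence $MT$ maps this kernel onto a dense subspace of $L^p_\bullet$.

Given a target, choose the variations of $q_0,q_1,\dots,q_k,v$ one after another. For $i\le k-1$, use the variation of $q_i$ to match the edge part of the $i$-th component exactly. For $i\ge2$, use the remaining freedom in $q_i$, or in $v$ if $i=k+1$, to approximate the interior part of the $(i-2)$-th component. Later choices do not affect the parts already treated. This proves the claim.

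\smallskip\noindent{\bf Step 2.} Gaining one order.

Let $r_k\in\cZ$ be the value of $\cK_k$ for $q_k=0$. Replace the variable $q_k\in\V$ by
\[
\ell=(K+\lambda_0MT)q_k+r_k\in\V^* .
\]
By Lemma \ref{ode}, this is an analytic change of variables. The derivative in the first $k$ variables remains Fredholm, since $q_k$ enters $\Xi_k$ only through $P$. By Lemma \ref{dense}, any zero of $\Xi_k$ is a limit of zeros with $\ell\in\cH^*$ and $v\in\V$.

At such a zero, $g$ vanishes to order $k-1$. Differentiating \eqref{torque} $k$ times shows that $r_k\in\cZ_{q_0}$. Lemma \ref{ode} then gives $q_k\in Y$, and
\[
\cK_k=Kq_k+r_k=\ell-\lambda_0MTq_k\in\cH^* .
\]
Put $q_{k+1}=T^{-1}v\in\V$. Since $M:\cH\to\cH^*$ is invertible, the equation $P_k+\hat\cK_k=0$ determines an element of $\cH$ in the place of $Tq_{k+2}$. We have obtained a zero of $\Xi_{k+1}$. Its entries $q_0,\dots,q_{k-1}$ are as close as we wish to the original ones in $Y$, and $q_k$ is as close as we wish in $\V$.

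\smallskip\noindent{\bf Step 3.} Conclusion.

Apply Lemma \ref{dense} to $(q_0,f)\mapsto\hat\cK(q_0)-f$ on $U\times L^p_\bullet$, with the dense subspace $\cH^*$. After an arbitrarily small change of the given $q_0$, we have $\hat\cK(q_0)\in\cH^*$. With the given $q_1\in\V$, we can then solve $\Xi_1=0$ for $v$.

Now apply Step 2 for $k=1,2,\dots$, with changes smaller than $2^{-k}\eta$. Each $q_j$ lies in $Y$ from some stage on, and converges in $Y$. Every equation $P_j+\hat\cK_j=0$ involves finitely many of these variables, so it holds in the limit. The limiting pair is compatible, and it lies within $C\eta$ of the given one in $Y\times\V$. \qed

\begin{thebibliography}{99}

\bibitem{ADN} S. Agmon, A. Douglis and L. Nirenberg, Estimates near the boundary for solutions of elliptic partial differential equations satisfying general boundary conditions II, Comm. Pure Appl. Math. 17 (1964).

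\bibitem{Am} D. M. Ambrose, Well-posedness of vortex sheets with surface tension, SIAM J. Math. Anal. 35 (2003).

\bibitem{AM} D. M. Ambrose and N. Masmoudi, Well-posedness of 3D vortex sheets with surface tension, Commun. Math. Sci. 5 (2007).

\bibitem{ABDG} C. Amrouche, C. Bernardi, M. Dauge and V. Girault, Vector potentials in three-dimensional non-smooth domains, Math. Methods Appl. Sci. 21 (1998).

\bibitem{BG} K. Beyer and M. G\"unther, On the Cauchy problem for a capillary drop. I. Irrotational motion, Math. Methods Appl. Sci. 21 (1998).

\bibitem{CCS} C.-H. A. Cheng, D. Coutand and S. Shkoller, On the motion of vortex sheets with surface tension in three-dimensional Euler equations with vorticity, Comm. Pure Appl. Math. 61 (2008).

\bibitem{CES} M. Colombo, N. Edelen and L. Spolaor, The singular set of minimal surfaces near polyhedral cones, J. Differential Geom. 120 (2022).

\bibitem{DBWG} F. Da, C. Batty, C. Wojtan and E. Grinspun, Double bubbles sans toil and trouble: discrete circulation-preserving vortex sheets for soap films and foams, ACM Trans. Graph. 34 (2015).

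\bibitem{DH} C. M. Dafermos and W. J. Hrusa, Energy methods for quasilinear hyperbolic initial-boundary value problems. Applications to elastodynamics, Arch. Ration. Mech. Anal. 87 (1985).

\bibitem{DGK} D. Depner, H. Garcke and Y. Kohsaka, Mean curvature flow with triple junctions in higher space dimensions, Arch. Ration. Mech. Anal. 211 (2014).

\bibitem{GG} H. Garcke and M. G\"o\ss wein, On the surface diffusion flow with triple junctions in higher space dimensions, arXiv:1907.11682.

\bibitem{GS} J. Geng and Z. Shen, The Neumann problem and Helmholtz decomposition in convex domains, J. Funct. Anal. 259 (2010).

\bibitem{Gi} M. Giaquinta, Multiple Integrals in the Calculus of Variations and Nonlinear Elliptic Systems, Princeton University Press, 1983.

\bibitem{Gr} P. Grisvard, Elliptic Problems in Nonsmooth Domains, Pitman, 1985.

\bibitem{HLW} J. Huang, S. Li and C. Wang, Local well-posedness for compressible capillary-gravity water waves with acute contact angles, arXiv:2608.16007.

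\bibitem{Ko} V. A. Kondratiev, Boundary value problems for elliptic equations in domains with conical or angular points, Trudy Moskov. Mat. Obshch. 16 (1967).

\bibitem{La} D. Lannes, A stability criterion for two-fluid interfaces and applications, Arch. Ration. Mech. Anal. 208 (2013).

\bibitem{Lu} J. C. Luke, A variational principle for a fluid with a free surface, J. Fluid Mech. 27 (1967).

\bibitem{MW1} M. Ming and C. Wang, Water-waves problem with surface tension in a corner domain II: the local well-posedness, Comm. Pure Appl. Math. 74 (2021).

\bibitem{MW2} M. Ming and C. Wang, Local well-posedness of the capillary-gravity water waves with acute contact angles, arXiv:2112.14001.

\bibitem{MZZ} M. Ming, P. Zhang and Z. Zhang, Large time well-posedness of the three-dimensional capillary-gravity waves in the long wave regime, Arch. Ration. Mech. Anal. 204 (2012).

\bibitem{dP} T. de Poyferr\'e, A priori estimates for water waves with emerging bottom, Arch. Ration. Mech. Anal. 232 (2019).

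\bibitem{RM} J. Rauch and F. Massey, Differentiability of solutions to hyperbolic initial-boundary value problems, Trans. Amer. Math. Soc. 189 (1974).

\bibitem{RT} F. Rousset and N. Tzvetkov, Transverse instability of the line solitary water-waves, Invent. Math. 184 (2011).

\bibitem{SW} F. Schulze and B. White, A local regularity theorem for mean curvature flow with triple edges, J. Reine Angew. Math. 758 (2020).

\bibitem{SZ} J. Shatah and C. Zeng, Local well-posedness for fluid interface problems, Arch. Ration. Mech. Anal. 199 (2011).

\bibitem{Ta} J. E. Taylor, The structure of singularities in soap-bubble-like and soap-film-like minimal surfaces, Ann. of Math. 103 (1976).

\end{thebibliography}

\end{document}
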